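\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\IE{{\mathbb E}}\def\IP{{\mathbb P}}\def\IR{{\mathbb R}}\def\IZ{{\mathbb Z}}\def\IB{{\mathbb B}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}\def\cM{{\mathcal M}}\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}
\def\ov{\overline}\def\wt{\widetilde}\def\wh{\widehat}\def\ve{\varepsilon}
\def\per{{\rm per}}\def\capa{{\rm cap}}
\title{\large\bf LARGE DEVIATIONS FOR THE CLUSTERS OF THE VACANT SET\\ OF RANDOM INTERLACEMENTS}
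\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that throughout the supercritical phase of the vacant set of random interlacements on $\IZ^d$, $d\ge3$, the density profile of the infinite cluster satisfies a large deviation principle at speed $N^{d-2}$, with an explicit rate function. As an application we find, for every excess $\nu<1$, the exact exponential cost for a large box to have a fraction at least $\nu$ of its points outside the infinite cluster, which answers a question of Sznitman. We describe the profiles under the corresponding conditioning, and give a necessary and sufficient condition on the percolation function for droplets to appear. At every non-critical level we also determine the constant in the stretched exponential tail of the volume of a finite cluster, and show that a large finite cluster has the shape of a Euclidean ball.
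\end{abstract}

\section{Introduction}

This article deals with atypical macroscopic behavior of the clusters in the vacant set of random interlacements on $\IZ^d$, $d\ge3$. For supercritical Bernoulli percolation such questions lead to surface order large deviations and to the Wulff crystal, see \cite{Cerf}, and \cite{Bod} for the Ising model. For random interlacements the cost has the order of a capacity, and it has been computed for several specific disconnection events, see \cite{LS14}, \cite{NS}, \cite{SzHoles}, \cite{SzExcess}, \cite{SzBubble}. Here we derive a large deviation principle for the infinite cluster itself, and we solve the counterpart of the Wulff problem for finite clusters.

\medskip
Let us state the results more precisely. We write $\cV^u$ for the vacant set at level $u$, $u_*\in(0,\infty)$ for its critical level, see \cite{Sz10}, \cite{SS}, $\cC^u(0)$ for the cluster of the origin, and $\cC^u_\infty$ for the set of points with an infinite cluster. We set
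\begin{equation}\label{0.1}
\theta(v)=\IP[0\in\cC^v_\infty],\quad \theta_0=1-\theta,\quad \ov\theta_0=\theta_0\,1_{[0,u_*)}+1_{[u_*,\infty)},\quad b_*=\sqrt{u_*}.
\end{equation}
It is not known whether $\theta(u_*)=0$, and we do not assume it. We also set
\begin{equation}\label{0.2}
\cD(\varphi)=\frac1{2d}\int_{\IR^d}|\nabla\varphi|^2dz,
\end{equation}
and denote by $D^1(\IR^d)$ the space of functions with $\cD(\varphi)<\infty$ such that $\{|\varphi|>t\}$ has finite measure for all $t>0$.

Let $D=[-1,1]^d$ and $D_N=ND\cap\IZ^d$. For $0<u<u_*$ and $\theta_0(u)\le\nu<1$, Sznitman studied in \cite{SzExcess} the event $\cA_N$ that at least $\nu|D_N|$ points of $D_N$ are not connected in $\cV^u$ to $\{|x|_\infty=2N\}$. A lower bound on its probability had been obtained in \cite{SzBulk}, \cite{SzC1}, with exponential rate $N^{d-2}\,\ov J_{u,\nu}$, where
\begin{equation}\label{0.3}
\ov J_{u,\nu}=\min\{\cD(\varphi);\ \varphi\ge0,\ \varphi\in D^1(\IR^d),\ m(\varphi)\ge\nu\},\quad m(\varphi)=\frac1{|D|}\int_D\ov\theta_0\big((\sqrt u+\varphi)^2\big)dz.
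\end{equation}
The main theorem of \cite{SzExcess} is an upper bound, in the strongly percolative regime, which matches this rate for a small excess. The restriction on $\nu$ was removed in \cite{SzBubble}, up to an equality of critical levels that was then proved in \cite{DGRST}. Thus $\ov J_{u,\nu}$ is known to govern $\IP[\cA_N]$ for all $u$ and $\nu$ as above. These results concern disconnection from the boundary of a box of size comparable to $N$. The case of the larger event
\begin{equation}\label{0.4}
\cA^\infty_N=\{|D_N\setminus\cC^u_\infty|\ge\nu|D_N|\}\supseteq\cA_N
\end{equation}
is stated as an open problem in the closing remark of \cite{SzExcess}, and again in Remark 5.2 2) of \cite{SzBubble}.

\medskip
Our main result treats all macroscopic deviations of $\cC^u_\infty$ at once. Let $\cM$ be the compact metrizable space of measurable $\rho:\IR^d\to[0,1]$, with the weak-$*$ topology of $L^\infty(\IR^d)$. Define $F:[0,1]\to[0,b_*]$ by
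\begin{equation}\label{0.5}
F(s)=b_*\ \text{ if } s\le\theta(u_*),\qquad \theta\big(F(s)^2\big)=s\ \text{ otherwise}.
\end{equation}
In Theorem \ref{thm:ldp} we show that for $0<u<u_*$ the profiles $z\mapsto1\{[Nz]\in\cC^u_\infty\}$ (with $[\cdot]$ the coordinatewise integer part) satisfy a large deviation principle on $\cM$, at speed $N^{d-2}$, with the good rate function
\begin{equation}\label{0.6}
I_u(\rho)=\cD\big(F(\rho)\big)\ \text{ if } F(\rho)-\sqrt u\in D^1(\IR^d),\qquad I_u(\rho)=\infty\ \text{ otherwise}.
\end{equation}
In Theorem \ref{thm:excess} we answer the above question:
\begin{equation}\label{0.7}
\lim_N\frac1{N^{d-2}}\log\IP[\cA^\infty_N]=-\ov J_{u,\nu},\quad\text{for all } 0<u<u_* \text{ and } \theta_0(u)\le\nu<1.
\end{equation}
We also show that conditionally on $\cA_N^\infty$ the profiles of the occupation times and of the infinite cluster are close to $(\sqrt u+\varphi)^2$ and $1-\ov\theta_0((\sqrt u+\varphi)^2)$, for a minimizer $\varphi$ of \eqref{0.3}. For the disconnection of a fixed body, the behavior of the occupation times was found in \cite{CN}.

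The set where a minimizer equals $b_*-\sqrt u$ is therefore a droplet, in which the infinite cluster has vanishing density. Whether droplets occur for $\nu$ close to $1$ is another question of \cite{SzExcess}. Its link with the behavior of $\theta$ near $u_*$ is discussed in Remark 2 of \cite{SzC1} and Remark 5.2 3) of \cite{SzBubble}. We prove in Theorem \ref{thm:drop} that they occur if and only if
\begin{equation}\label{0.8}
\int_0^{u_*}\frac{dv}{\sqrt{\theta(v)}}<\infty.
\end{equation}
We do not know how to decide whether \eqref{0.8} holds, see Remark \ref{rem:open}.

Finally, in Theorem \ref{thm:fin} we show that for every positive $u\ne u_*$,
\begin{align}
&\lim_n\frac1{n^{(d-2)/d}}\log\IP[n\le|\cC^u(0)|<\infty]=-\kappa_u,\quad\text{where}\label{0.9}\\
&\kappa_u=\inf\Big\{(b_*-\sqrt u)^2\,\cD(h_r)+\cD(w);\ \int_{\IB_r}\theta\big((b_*-w)^2\big)dz\ge1\Big\}.\label{0.10}
\end{align}
Here $\IB_r$ is the centered Euclidean ball of radius $r$, $h_r(z)=1\wedge(r/|z|)^{d-2}$ is its equilibrium potential, and the infimum runs over $r>0$ and $w\in H^1_0(\IB_r)$ with $0\le w\le b_*$. The conditioned cluster is asymptotically spread over a Euclidean ball. Earlier results include bounds on this volume for small $u$ in \cite{Te11}, the order $n^{(d-2)/d}$ for level sets of the Gaussian free field in \cite{PS}, and the nearly spherical shape of holes in a thickened cluster in \cite{SzHoles}.

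\medskip
We now comment on the proofs. In \cite{SzExcess} and \cite{SzBubble} the central difficulty is to attach the correct cost to the irregular ``bubbles'' secluded by the interlacements. In \cite{SzBubble} this is done with the method of enlargement of obstacles and the resonance sets of \cite{NS}. We proceed differently. Outside an event of small probability, the square root of the local level converges along subsequences to a function $\psi$ of finite energy. The boxes where this approximation fails, or where the local connectivity is abnormal, have total \emph{perimeter} $o(N^{d-1})$. Hence a union of large clusters can only have a macroscopic boundary where $\psi$ reaches $b_*$. By compactness in $BV$, its limiting density $\rho$ is such that $F(\rho)$ is a Sobolev function, equal at almost every point to $\psi$ or to $b_*$. No sharp constant is needed for this. But the gradient of such a function equals almost everywhere $\nabla\psi$ or $0$, and the sharp inequality $\cD(F(\rho))\le\cD(\psi)$ follows.

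The use of perimeter bounds is borrowed from the Wulff construction \cite{Cerf}, \cite{Bod}. The exponential bounds on occupation times and the tilted measures come from Li and Sznitman \cite{LS15}, \cite{LS14}. The deep inputs are the sharpness theorem of \cite{DGRST} and the local uniqueness theorem of \cite{GRS}. We use none of the estimates of \cite{SzExcess}, \cite{SzBubble}, \cite{NS}.

\medskip
The article is organized as follows. Section 1 recalls the known results that we need and proves two exponential bounds. Section 2 controls the oscillations of the local levels and the occurrence of bad boxes. Section 3 contains the key Proposition \ref{prop:lim}, which describes the scaling limits. The large deviation principle and \eqref{0.7} are proved in Section 4. Section 5 is about droplets, and Section 6 about finite clusters.

Constants $c,c'$ are positive and finite, and may change from line to line, whereas numbered constants are fixed. They depend only on $d$ and on the parameters displayed.

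\section{Notation, known results and exponential bounds}

In this section we fix the notation, state the results that we quote, and derive two bounds on the field of occupation times.

We write $B(x,r)$ and $S(x,r)$ for the closed ball and the sphere in $\IZ^d$ for the sup-norm, which is also used for diameters. We write $\IB(z,r)$ for the open Euclidean ball in $\IR^d$. For $Z\subseteq\IZ^d$, $\per(Z)$ is the number of edges with exactly one end in $Z$. For functions on $\IZ^d$, $\langle\cdot,\cdot\rangle$ is the usual scalar product, and $\cE(h)=\frac1{2d}\sum_{\{x,y\}}(h(x)-h(y))^2$, where the sum runs over the edges. By the Sobolev and H\"older inequalities,
\begin{equation}\label{sob}
\textstyle\sum_{x\in Z}h(x)^2\le c\,|Z|^{2/d}\,\cE(h),\quad\text{for finitely supported } h.
\end{equation}
We let $P_x$ be the law of the simple random walk $X$ with unit jump rate, and $g(\cdot,\cdot)$ its Green function. Further, $T_K$ is the exit time from $K$, and $\wt H_K$ the first time in $K$ after the first jump. For finite $K$, $e_K(x)=P_x[\wt H_K=\infty]1_K(x)$ is the equilibrium measure, and $\capa(K)$ its mass.

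We denote by $(L^u_x)_{x\in\IZ^d}$ the occupation times of the interlacements at level $u$, so that $\cV^u=\{x;L^u_x=0\}$. This field increases with $u$, and
\begin{equation}\label{poi}
\begin{array}{l}
\text{on a finite set $K$, $L^u$ is the total occupation field of a Poisson number,}\\
\text{with mean $u\,\capa(K)$, of independent walks with initial law $e_K/\capa(K)$.}
\end{array}
\end{equation}
The law of $\cV^u$ is ergodic under translations, see \cite{Sz10}. The function $\theta$ is continuous on $[0,u_*)$, see \cite{Te09}. It is left-continuous, being a decreasing limit of continuous non-increasing functions. Considering the trajectories with label in $(v,v']$ that visit $0$, one finds
\begin{equation}\label{strict}
\theta(v')\le e^{-(v'-v)/g(0,0)}\,\theta(v),\quad\text{for } v\le v'.
\end{equation}
Thus $F$ in \eqref{0.5} is well defined, continuous and non-increasing, and
\begin{equation}\label{F}
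F(\theta(b^2))=b\wedge b_*\ \text{ for } b\ge0,\qquad \theta(F(s)^2)=s\vee\theta(u_*)\ \text{ for } 0\le s\le1.
\end{equation}

Let ${\rm Exist}(r,v)$ be the event that $\cV^v\cap B(0,r)$ has a cluster of diameter at least $r/5$. Let ${\rm Unique}(r,v)$ be the event that all clusters of $\cV^v\cap B(0,r)$ of diameter at least $r/10$ are connected in $\cV^v\cap B(0,2r)$. By Theorem 1.2 of \cite{DGRST} and Theorem 1.1 of \cite{GRS}, for all $r\ge1$,
\begin{align}
&\IP[0\leftrightarrow S(0,r)\text{ in }\cV^v]\le c(v)\,e^{-r^c},&&\text{if } v>u_*,\label{sub}\\
&\sup\nolimits_{v'\le v}\IP\big[\big({\rm Exist}(r,v')\cap{\rm Unique}(r,v')\big)^c\big]\le c(v)\,e^{-r^c},&&\text{if } v<u_*,\label{sup}\\
&\IP[0\leftrightarrow S(0,r)\text{ in }\cV^v,\ 0\notin\cC^v_\infty]\le c(v)\,e^{-r^{c'(v)}},&&\text{if } v<u_*.\label{nlf}
\end{align}

We freely use the following standard facts about Sobolev functions, for which \cite{LL} is a general reference. The space $D^1(\IR^d)$ embeds in $L^{2d/(d-2)}$, and $C_c^\infty$ is dense in it. A function with gradient in $L^2(\IR^d)$ is the sum of a constant and of an element of $D^1(\IR^d)$. The gradients of two functions of $H^1_{\rm loc}$ agree a.e.\ on the set where the functions agree.

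\medskip
A \emph{tilt} is a positive function $f$ on $\IZ^d$ equal to $1$ outside a finite set. We then set $V_f(x)=1-\frac1{2d}\sum_{y\sim x}f(y)/f(x)$. When $\chi$ is constant outside a finite set, summation by parts gives
\begin{equation}\label{ground}
\cE(f\chi)-\langle V_f,f^2\chi^2\rangle=\frac1{2d}\sum_{\{x,y\}}f(x)f(y)(\chi(x)-\chi(y))^2\ge(\min f)^2\,\cE(\chi).
\end{equation}
The next lemma is in essence contained in \cite{LS15} and \cite{LS14}. We include its short proof.

\begin{lemma}\label{lem:lap}
Let $u>0$. For finitely supported $V$,
\begin{equation}\label{lap}
\log\IE[e^{\langle V,L^u\rangle}]\le\sup\{\langle V,h^2\rangle-\cE(h);\ h=\sqrt u\text{ outside a finite set}\}.
\end{equation}
For every tilt $f$, $\IP_f=e^{\langle V_f,L^u\rangle}\,\IP$ is a probability.
\end{lemma}

\begin{proof}
Let $K$ be a box containing the support of $V$, and $A$ the inverse of the matrix $(g(x,y))_{x,y\in K}$. Then $A1=e_K$, and $\langle\phi,A\phi\rangle$ is the infimum of $\cE$ over the finitely supported extensions of $\phi\in\IR^K$. The walk observed only while in $K$ has generator $-A$, and is killed at rate $e_K$. If $A-V$ is positive definite, the Feynman--Kac formula shows that $\gamma(x)=E_x[\exp\int_0^\infty V(X_s)ds]$ equals $(A-V)^{-1}e_K$ on $K$. With $\phi=\sqrt u(\gamma-1)$, \eqref{poi} then yields
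\begin{equation}\label{lap2}
\log\IE[e^{\langle V,L^u\rangle}]=u\langle e_K,\gamma-1\rangle=\langle V,(\sqrt u+\phi)^2\rangle-\langle\phi,A\phi\rangle.
\end{equation}
If the supremum $\Gamma$ in \eqref{lap} is finite, then $A-V$ is non-negative definite. So \eqref{lap2} applies to $tV$ for $0<t<1$, and gives $\log\IE[e^{t\langle V,L^u\rangle}]\le t\,\Gamma$. Fatou's lemma proves \eqref{lap}.

For $V=V_f$, the matrix $A-V$ is positive definite by \eqref{ground}. Take $K$ so large that $f=1$ on its inner boundary and outside $K$. Since $f-1=\sum_yg(\cdot,y)V_f(y)f(y)$, we have $(A-V_f)f=e_K$. Thus $\gamma=f$, and \eqref{lap2} vanishes.
\end{proof}

\begin{lemma}\label{lem:conc}
For $u,\ve>0$, a tilt $f$, and a finite non-empty $Z\subseteq\IZ^d$,
\begin{equation}\label{conc}
\IP_f\Big[\Big|\frac1{|Z|}\sum_{x\in Z}\frac{L^u_x}{f(x)^2}-u\Big|\ge\ve\Big]\le2\exp\{-c(u,\ve,\min f)\,|Z|^{\frac{d-2}d}\}.
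\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{lap} with $V=V_f\pm\lambda f^{-2}1_Z$, $\lambda>0$, and write $h=f(\sqrt u+\phi)$, with $\phi$ finitely supported. By \eqref{ground} and $2\sqrt u|\phi|\le\ve/2+2u\phi^2/\ve$,
\[
\langle V,h^2\rangle-\cE(h)\le\lambda(\pm u+\ve/2)|Z|+\lambda(1+2u/\ve)\textstyle\sum_Z\phi^2-(\min f)^2\cE(\phi).
\]
By \eqref{sob} the last two terms have a non-positive sum when $\lambda=c(u,\ve,\min f)|Z|^{-2/d}$. Chebyshev's inequality bounds the probability by $2e^{-\lambda\ve|Z|/2}$.
\end{proof}

\section{Local levels and bad boxes}

In this section we prove the two probabilistic estimates behind the scaling limits of Section 3. From now on $u$ is positive and different from $u_*$.

For $r$ a power of $2$, an \emph{$r$-box} is a set $B=(z+[0,r)^d)\cap\IZ^d$ with base point $z\in r\IZ^d$. Two $r$-boxes are neighbors when they share a face. The square root of the local level of $B$ is
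\begin{equation}
\sigma_B=\Big(\frac1{|B|}\sum_{x\in B}L^u_x\Big)^{1/2}.
\end{equation}
We define the scales
\begin{equation}\label{scales}
L_0,\ L_1,\ L_2,\ M\quad\text{as the largest powers of $2$ not exceeding}\quad e^{\sqrt{\log N}},\ N^{3/4},\ N,\ N^{\log N},
\end{equation}
and set $\Lambda=[-2M,2M)^d\cap\IZ^d$ and $\Lambda'=[-M,M)^d\cap\IZ^d$. Note that $L_0=N^{o(1)}$, that every positive power of $L_0$ dominates every power of $\log N$, and that $\log|\Lambda|\le c(\log N)^2$.

The first lemma says that at each scale the local levels have an energy of order at most $N^{d-2}$, once their typical fluctuations are discounted. With a sum over the unordered pairs of neighboring $r$-boxes in $\Lambda$, set
\begin{equation}
\cR_r=\sum_{\{B,B'\}}\big(r^{d-2}(\sigma_B-\sigma_{B'})^2-(\log N)^3\big)_+.
\end{equation}

\begin{lemma}\label{lem:rough}
There is a constant $c_1$ such that for all $a>0$,
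\[
\limsup_NN^{2-d}\log\IP\big[\max\nolimits_{r\le L_2}\cR_r>c_1aN^{d-2}\big]\le-a.
\]
\end{lemma}

\begin{proof}
For $h:\IZ^d\to\IR$ let $h_B$ be the quadratic mean of $h$ over $B$. If $\ov h$ is the average of $h$ over $B\cup B'$, then $(h_B-|\ov h|)^2\le r^{-d}\sum_B(h-\ov h)^2$, and likewise for $B'$. The Poincar\'e inequality in $B\cup B'$ thus gives
\begin{equation}\label{poinc}
\textstyle\sum_{\{B,B'\}}r^{d-2}(h_B-h_{B'})^2\le c_1\,\cE(h).
\end{equation}
For $t>0$ and $\alpha,\beta\ge0$ set $q_t(\alpha,\beta)=(1-t)\alpha^2+(1-t^{-1})\beta^2\le(\alpha-\beta)^2$. Order each pair $p=\{B,B'\}$ arbitrarily, and choose numbers $t_p>0$. The exponent below is of the form $\langle V,L^u\rangle$, and $\langle V,h^2\rangle\le\cE(h)$ for all $h$ by \eqref{poinc}. Hence by \eqref{lap},
\begin{equation}\label{lin}
\IE\big[\exp\big\{c_1^{-1}r^{d-2}\textstyle\sum_pq_{t_p}(\sigma_B,\sigma_{B'})\big\}\big]\le1.
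\end{equation}
Let $T$ consist of the numbers $jN^{-2d}$, $1\le j\le N^{2d}$, and their inverses. If $\beta\le\alpha$ and $0<\alpha^2\le N^d$, a choice of $t\in T\cap[\beta/\alpha,\beta/\alpha+N^{-2d}]$ gives $q_t(\alpha,\beta)\ge(\alpha-\beta)^2-N^{-d}$. The case $\alpha\le\beta$ is symmetric. Set $\pi(1)=1$, and $\pi(t)=\exp\{(1-(\log N)^3)/c_1\}$ for $t\ne1$. Since $q_1=0$, for large $N$, $r\le N$ and $\alpha^2,\beta^2\le N^d$ we get
\[
\exp\big\{c_1^{-1}\big(r^{d-2}(\alpha-\beta)^2-(\log N)^3\big)_+\big\}\le\sum_{t\in T}\pi(t)\exp\{c_1^{-1}r^{d-2}q_t(\alpha,\beta)\}.
\]
We multiply over the pairs, expand the product and use \eqref{lin}. For large $N$ we obtain
\[
\IE\big[e^{\cR_r/c_1},\ \max\nolimits_\Lambda L^u\le N^d\big]\le\Big(\sum_{t\in T}\pi(t)\Big)^{d|\Lambda|}\le2.
\]
By \eqref{poi}, $L^u_0$ has an exponential moment, so $\IP[\max_\Lambda L^u>N^d]\le c(u)|\Lambda|e^{-cN^d}$. There are at most $c\log N$ values of $r$, and the claim follows.
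\end{proof}

We now relate the local levels to connectivity. A cluster of $\cV^u$ is \emph{large} if its diameter is at least $2L_0$. All large clusters are contained in
\begin{equation}
W=\{x\in\IZ^d;\ x\leftrightarrow S(x,L_0)\text{ in }\cV^u\}.
\end{equation}
To an $L_0$-box $B$ with base point $z$ we attach $\wt B=B(z,4L_0)$ and $U=B(z,R)$, where $R=L_0^{d+1}$, as well as the density $p_B=|W\cap B|/|B|$. We say that $B$ is \emph{well connected} if some cluster of $\cV^u\cap\wt B$ has diameter at least $2L_0$, contains $W\cap B$, and meets $B$ and each of its $2d$ neighbors. Note that
\begin{equation}\label{prop}
\begin{array}{l}
\text{if a union $\cS$ of large clusters meets a well connected box $B$, then}\\
\text{$\cS\cap B=W\cap B$, and $\cS$ meets all neighbors of $B$.}
\end{array}
\end{equation}
Throughout, $\ve$ ranges over the rationals with $0<3\ve<\min\{1,b_*,|b_*-\sqrt u|\}$. We say that $B$ is
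\begin{itemize}
\item \emph{$\ve$-bad}, if either $\sigma_B\le b_*-\ve$ and $B$ is not well connected, or $\sigma_B\ge b_*+\ve$ and $p_B>0$;
\item \emph{$\ve$-atypical}, if $|F(p_B)-\sigma_B\wedge b_*|>\ve$.
\end{itemize}
Both properties depend only on the restriction of $L^u$ to $\wt B$.

The proof of the next lemma uses the familiar device of conditioning on the endpoints of excursions, see for instance \cite{AP}. We can afford a ratio $R/L_0$ so large that neither sprinkling nor monotonicity is needed for the bad boxes.

\begin{lemma}\label{lem:dec}
Given $\ve$, there are $\delta_N\to0$ such that the following holds for large $N$. If $B_1,\dots,B_k$ are $L_0$-boxes with base points at mutual sup-distance at least $3R$, there is a $\sigma$-algebra $\cF$ such that the $L^u_x$, $x\notin\bigcup_iU_i$, are $\cF$-measurable, the restrictions of $L^u$ to the $\wt B_i$ are independent given $\cF$, and
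\begin{equation}\label{dec}
\IP[B_i\text{ is $\ve$-bad}\,|\,\cF]\le e^{-L_0^c},\qquad\IP[B_i\text{ is $\ve$-atypical}\,|\,\cF]\le\delta_N.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: one box at an arbitrary level.} In this step we apply the above definitions to the field $L^v$, $v\ge0$. Let $s=L_0/4$, and suppose that the translates of ${\rm Exist}(s,v)$ and ${\rm Unique}(2s,v)$ occur at every $y\in B(z,3L_0)$. The clusters provided by the first event at two neighboring sites are connected in $\wt B$, by the second event. Any $x\in W\cap B$ is likewise connected to the cluster provided at $x$. So $B$ is well connected.

We use this and \eqref{sup} when $\sqrt v\le b_*-\ve/2$. When $\sqrt v>b_*-\ve/2$, we bound the probability of $\{\sigma_B\le b_*-\ve\}$ by monotonicity in $v$ and Lemma \ref{lem:conc} with $f=1$. The second kind of bad box is handled in the same way, with \eqref{sub} and the threshold $b_*+\ve/2$. Thus for large $N$,
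\begin{equation}\label{one}
\sup\nolimits_{v\ge0}\IP[B\text{ is $\ve$-bad for }L^v]\le e^{-L_0^c}.
\end{equation}
Similarly, at any level $v\ge(b_*+\frac32)^2$, the increasing event
\begin{equation}\label{high}
\{\sigma_B\ge b_*+1,\ p_B=0\}\quad\text{has probability at least } 1-e^{-L_0^c}.
\end{equation}
For fixed $v$ we have $W\supseteq\cC^v_\infty$ and $\IP[0\in W]\to\theta(v)$. By the ergodic theorem $p_B\to\theta(v)$ in probability, and hence $F(p_B)\to\sqrt v\wedge b_*$. Also $\sigma_B\to\sqrt v$. These variables are non-decreasing in $v$, and their limits are continuous. Therefore
\begin{equation}\label{lln}
F(p_B)-\sqrt v\wedge b_*\to0\ \text{ and }\ \sigma_B-\sqrt v\to0\ \text{ in probability, uniformly in } v\le(b_*+2)^2.
\end{equation}

\emph{Step 2: a fixed number of walks.} Let $Q_n$ be the law of the total occupation field on $\wt B$ of $n$ independent walks with initial law $e_{\wt B}/\capa(\wt B)$, and $v=n/\capa(\wt B)$. By \eqref{poi} and Stirling's formula, $Q_n[E]\le c\sqrt{n+1}\,\IP[L^v\in E]$ for any event $E$. For increasing or decreasing $E$ one even has $Q_n[E]\le c\,\IP[L^v\in E]$, since a Poisson variable with mean $n$ is at least $n$, resp.\ at most $n$, with probability bounded below.

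Let $n_0=[(b_*+2)^2\capa(\wt B)]\le cL_0^{d-2}$. By \eqref{one}, the $Q_n$-probability that $B$ is $\ve$-bad is at most $e^{-L_0^c}$ for $n\le n_0$. If $B$ is $\ve$-atypical, one of the two differences in \eqref{lln} is above $\ve/2$ or below $-\ve/2$. These are four monotone events. So the $Q_n$-probability that $B$ is $\ve$-atypical tends to $0$, uniformly in $n\le n_0$. Finally, \eqref{high} holds under $Q_{n_0}$, with another constant.

\emph{Step 3: decoupling.} We use \eqref{poi} with a box $K$ that contains all $U_i$ in its interior. A \emph{piece} in $U_i$ is a maximal stretch of one of the walks that stays in $U_i$ and visits $\wt B_i$. Let $\cF$ be generated by what remains of the trajectories when the pieces are erased, including the places of the erasures and the positions $y,y'\notin U_i$ just before and after each piece. The weight of a path is a product over its steps. So given $\cF$ the pieces are independent. Each is a walk from $y$ to $y'$ through $U_i$, conditioned to visit $\wt B_i$, with i.i.d.\ exponential holding times.

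We drop the index $i$. The \emph{core} of a path is its part between its first and last visits to $\wt B$. Set $k(x,y)=P_x[T_U<\wt H_{\wt B},X_{T_U}=y]$. Consider a discrete path $\gamma$ with $|\gamma|$ steps and with endpoints $x,x'$ in the inner boundary of $\wt B$. By reversibility, the conditional probability that a piece has core $\gamma$ is proportional to
\begin{equation}\label{core}
k(x,y)\,(2d)^{-|\gamma|}\,k(x',y')\,1\{\gamma\subseteq U\}.
\end{equation}
A walk as in Step 2 has core $\gamma$ with probability $\mu(\gamma)=e_{\wt B}(x)(2d)^{-|\gamma|}e_{\wt B}(x')/\capa(\wt B)$.

The function $H(x)=P_x[X_{T_U}=y]$ is positive and harmonic in $U$. By the Harnack inequality and the gradient estimate, see Section 1.7 of \cite{Law}, $|H-H(z)|\le cH(z)L_0/R$ on $\wt B$. Hence
\[
k(x,y)=H(x)-E_x\big[\wt H_{\wt B}<T_U,\ H(X_{\wt H_{\wt B}})\big]=H(z)\big(P_x[T_U<\wt H_{\wt B}]+O(L_0/R)\big).
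\]
A walk starting outside $U$ visits $\wt B$ with probability at most $cL_0/R$. So the last probability is $e_{\wt B}(x)+O(L_0/R)$, and $\mu(\gamma\not\subseteq U)\le cL_0/R$. Moreover $e_{\wt B}(x)\ge c/L_0$, by the gambler's ruin estimate. Thus $k(x,y)=H(z)e_{\wt B}(x)(1+O(L_0^2/R))$, and the law given by \eqref{core} is at most $(1+cL_0^2/R)\mu$.

Since $n_0L_0^2/R\to0$, for large $N$ the occupation field on $\wt B$ of any $n\le n_0$ pieces has conditional law at most $2Q_n$. The number of pieces in $U$ is $\cF$-measurable. When it is at most $n_0$, Step 2 gives \eqref{dec}. Otherwise we look at the first $n_0$ pieces. With conditional probability at least $1-2e^{-L_0^c}$ they realize the event in \eqref{high}. This event persists when the other pieces are added, and then $B$ is neither $\ve$-bad nor $\ve$-atypical.
\end{proof}

\section{Scaling limits of regular configurations}

In this section we first discard events of probability about $e^{-aN^{d-2}}$. We then describe, by a deterministic argument, the scaling limits of the remaining configurations.

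Fix a countable $\cG\subseteq C_c^\infty(\IR^d)$ such that each element of $C_c^\infty(\IR^d)$ is a $C^2$-limit of elements of $\cG$ supported in a common compact set.

\begin{lemma}\label{lem:reg}
For $a>0$ there are events $\Omega_N(a)$, and integers $k_\ve$ depending on $u,a,\ve$, such that
\begin{equation}\label{omega}
\limsup_NN^{2-d}\log\IP[\Omega_N(a)^c]\le-a,
\end{equation}
and such that for each $\ve$, $k\ge1$ and $g_1,\dots,g_k\in\cG$, for large $N$, on $\Omega_N(a)$:
\begin{equation}\label{reg}
\left\{\begin{array}{rl}
{\rm i)}&\cR_r\le c_1aN^{d-2}\text{ for all } r\le L_2,\\
{\rm ii)}&\text{fewer than $2k_\ve$ of the $L_2$-boxes in $\Lambda$ have } |\sigma_B-\sqrt u|\ge\ve,\\
{\rm iii)}&\text{$\Lambda$ contains at most $N^{d-3/2}$ $\ve$-bad boxes},\\
{\rm iv)}&\text{for all $x\in\Lambda$, the $\ve$-atypical boxes meeting $B(x,N)$ have total volume}\le\ve N^d,\\
{\rm v)}&\langle V_f,L^u\rangle\le aN^{d-2}\text{ for } f=\exp\{\sum_ig_i(\frac{\cdot-x_i}N)\}\text{ and all } x_1,\dots,x_k\in\Lambda,\\
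{\rm vi)}&\text{all finite clusters that meet $B(0,N^2)$ are contained in }\Lambda'.
\end{array}\right.
\end{equation}
\end{lemma}

\begin{proof}
There are countably many conditions. It suffices to check that each fails with probability at most $e^{-(a+o(1))N^{d-2}}$. One then lets $\Omega_N(a)$ require the first $j_N$ of them, where $j_N\to\infty$ slowly enough.

For i) this is Lemma \ref{lem:rough}. If ii) fails, $k_\ve$ boxes deviate in the same direction. By Lemma \ref{lem:conc} applied to their union, this has probability at most $2|\Lambda|^{k_\ve}\exp\{-c(u,\ve)k_\ve^{(d-2)/d}N^{d-2}\}$, and we take $k_\ve$ large.

For iii) and iv) we split the $L_0$-boxes into $(3R/L_0)^d=N^{o(1)}$ classes according to their base point modulo $3R$, and apply Lemma \ref{lem:dec} within each class. A class has $N^{d-2}$ bad boxes in $\Lambda$ with probability at most $(|\Lambda|e^{-L_0^c})^{N^{d-2}}$, and $|\Lambda|e^{-L_0^c}\to0$. At most $n=(N/R)^d=N^{d-o(1)}$ boxes of a class meet $B(x,N)$. More than $3^{-d}\ve n$ of them are atypical with probability at most $2^n\delta_N^{3^{-d}\ve n}\le e^{-n}$. Union bounds settle iii) and iv).

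By Lemma \ref{lem:lap}, v) fails with probability at most $|\Lambda|^ke^{-aN^{d-2}}$. For vi) we use \eqref{sub} or \eqref{nlf}.
\end{proof}

A sequence of configurations $\omega_N$, indexed by an infinite set of integers, is called \emph{$a$-regular} if $\omega_N\in\Omega_N(a)$ for large $N$. By \eqref{omega} and a diagonal argument,
\begin{equation}\label{cond}
\begin{array}{l}
\text{if $\IP[E_N]\ge e^{-(a_0+o(1))N^{d-2}}$, there are events $E'_N\subseteq E_N$ with $\IP[E'_N|E_N]\to1$}\\
\text{such that every sequence $\omega_N\in E'_N$ is $a$-regular for all $a>a_0$.}
\end{array}
\end{equation}

We next draw a geometric consequence of \eqref{reg} i). Set $\eta_r=(r/N)^{1/4}+(\log N)^{-2}$. For $2L_0\le r\le L_2$, an $r$-box $B\subseteq\Lambda$ is \emph{$\ve$-rough} if it contains an $\frac r2$-box $B'$ with $|\sigma_B-\sigma_{B'}|>\ve\eta_r/10$. For large $N$ the sum of the $\eta_r$ over the powers of $2$ up to $L_2$ is at most $10$. Hence, for an $L_0$-box $B$ contained in an $r$-box $B'\subseteq\Lambda$ with $r\le L_2$,
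\begin{equation}\label{chain}
|\sigma_B-\sigma_{B'}|\le\ve,\quad\text{unless $B$ lies in an $\ve$-rough box of size at most } r.
\end{equation}
For an $r$-box $B$, $\sigma_B$ lies between the extreme values of $\sigma$ on its $2^d$ sub-boxes. So a rough box contains two neighboring $\frac r2$-boxes whose values differ by at least $\ve\eta_r/(10d)$. For large $N$ this pair contributes at least $c\,\ve^2r^{d-2}\eta_r^2$ to $\cR_{r/2}$, because $L_0^{d-2}\gg(\log N)^7$. On $\Omega_N(a)$ the number $n_r$ of $\ve$-rough $r$-boxes therefore satisfies
\begin{equation}\label{count}
n_r\,r^{d-1}\le c\,a\,\ve^{-2}\,(r/N)^{1/2}\,N^{d-1}.
\end{equation}

Here is the main result of this section. Given points $x_N\in\Lambda'$, we view a function $h$ on $\IZ^d$ as the function $z\mapsto h(x_N+[Nz])$ on $\IR^d$, which we call its \emph{profile}.

\begin{proposition}\label{prop:lim}
Consider an $a$-regular sequence, points $x_N\in\Lambda'$, and sets $\cS_N$ that are unions of large clusters. Let $\ell_N$ and $\rho_N$ be the profiles of $L^u$ and $1_{\cS_N}$. Along a subsequence, $\ell_N\,dz\to\psi^2dz$ vaguely, with $\psi\ge0$, and $\rho_N\to\rho$ in $\cM$. Any such limit has the following properties.
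\begin{itemize}
\item[\rm i)] $\psi-\sqrt u\in D^1(\IR^d)$ and $\cD(\psi)\le a$. More generally, if $\psi_1,\dots,\psi_k$ arise along a common subsequence from points $x^i_N$ with $|x^i_N-x^j_N|/N\to\infty$ for $i\ne j$, then $\sum_i\cD(\psi_i)\le a$.
\item[\rm ii)] There is a measurable $\cU\subseteq\{\psi<b_*\}$ such that $\rho=\theta(\psi^2)1_\cU$ a.e.\ on $\{\psi\ne b_*\}$, and $\rho\le\theta(u_*)$ a.e.\ on $\{\psi=b_*\}$. If $\cS_N$ is the union of all large clusters, then $\cU=\{\psi<b_*\}$.
\item[\rm iii)] The function $F(\rho)=\psi1_\cU+b_*1_{\cU^c}$ belongs to $H^1_{\rm loc}$, and $\nabla F(\rho)=1_\cU\nabla\psi$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: convergence of the local levels.} Let $\psi_N$ equal $\sigma_B$ on each $L_1$-box $B$. Its profile, denoted by the same letter, is constant on cubes of side $\tau=L_1/N$. Let $O$ be a Euclidean ball. By \eqref{reg} i), summing over the pairs of neighboring cubes within distance $1$ of $O$,
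\begin{equation}\label{en}
\tau^{d-2}\sum(\sigma_B-\sigma_{B'})^2\le c_1a+c(O)\,N^2L_1^{-d}(\log N)^3=c_1a+o(1),
\end{equation}
since $3d/4>2$. So the multilinear interpolation of the values of $\psi_N$ at the centers of the cubes has Dirichlet integral at most $ca+o(1)$ in $O$, and its distance to $\psi_N$ in $L^2(O)$ tends to $0$. If $O$ is large, by \eqref{reg} ii) it contains a cube of side at least $\frac12$ on which $\psi_N$ has quadratic mean at most $\sqrt u+1$. By the Poincar\'e inequality and Rellich's theorem, along a subsequence $\psi_N\to\psi$ in $L^2_{\rm loc}$ and a.e., with $\nabla\psi\in L^2(\IR^d)$. As $\psi_N^2$ is the average of $\ell_N$ on cubes of side $\tau\to0$, we get $\ell_N\,dz\to\psi^2dz$. We can also assume that $\rho_N\to\rho$.

There is a constant $b\ge0$ with $\psi-b\in D^1(\IR^d)$. The norm of $\psi-b$ in $L^2(\IB(z,2d))$ tends to $0$ as $z\to\infty$. So for any $\ve$ the number of $L_2$-boxes in $\Lambda$ with $|\sigma_B-b|\le\ve$ tends to infinity. By \eqref{reg} ii), $b=\sqrt u$.

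\emph{Step 2: the energy bound.} For $g\in\cG$ and $f=\exp g(\frac{\cdot-x_N}N)$, the profile of $N^2V_f$ converges uniformly to $-\frac1{2d}(\Delta g+|\nabla g|^2)$, with supports in a fixed compact set. In the case of several centers the supports of the $g_i(\frac{\cdot-x^i_N}N)$ are eventually far apart, and $V_f$ is additive. Thus \eqref{reg} v) gives $\sum_iJ(\psi_i)\le a$, where
\[
J(\psi)=\sup_{g\in C_c^\infty}\ -\frac1{2d}\int(\Delta g+|\nabla g|^2)\,\psi^2dz.
\]
We check that $J(\psi)\ge\cD(\psi)$ by the classical smoothing argument for the functional of Donsker and Varadhan \cite{DV}. Let $\psi_t^2$ be the convolution of $\psi^2$ with the heat kernel at time $t$. By translation invariance $J(\psi_t)\le J(\psi)$, and by the Cauchy--Schwarz inequality $\cD(\psi_t)\le\cD(\psi)$. The function $\psi_t$ is smooth and positive, and tends to $\sqrt u$ at infinity. So it is bounded, and $\log(\psi_t/\sqrt u)\in D^1(\IR^d)$. Since
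\[
-\int(\Delta g+|\nabla g|^2)\psi_t^2=\int|\nabla\psi_t|^2-\int\psi_t^2\,|\nabla g-\nabla\log\psi_t|^2,
\]
the density of $C_c^\infty$ gives $J(\psi_t)=\cD(\psi_t)$. As $t\to0$, $\psi_t\to\psi$ in $L^2_{\rm loc}$, and $\cD(\psi)\le\liminf\cD(\psi_t)\le J(\psi)$. This proves i).

\emph{Step 3: compactness in $BV$.} Fix $\ve$. Let $Y$ be the union of the $\ve$-bad boxes in $\Lambda$ and of the $\ve$-rough boxes of size at most $L_1$. By \eqref{reg} iii) and \eqref{count}, the sum of the $(d-1)$-th powers of the sizes of these boxes is $o(N^{d-1})$. Hence
\begin{equation}\label{small}
\per(Y)=o(N^{d-1})\quad\text{and}\quad|Y|=o(N^d).
\end{equation}
Let $\chi_N$ be the indicator function of the union of the $L_0$-boxes that meet $\cS_N$ and are not in $Y$, and set
\[
w_N=(b_*-2\ve-\psi_N)_+\,\chi_N.
\]
We claim that for neighbors $x,y$ in $\Lambda$,
\begin{equation}\label{key}
|w_N(x)-w_N(y)|\le|\psi_N(x)-\psi_N(y)|+b_*\,|1_Y(x)-1_Y(y)|.
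\end{equation}
This is clear if $x$ or $y$ lies in $Y$, or if $w_N$ vanishes at both points. Otherwise, say $w_N(x)>0$. The $L_0$-box $B$ containing $x$ has $\sigma_B\le b_*-\ve$ by \eqref{chain}. It is not bad, so it is well connected. By \eqref{prop}, $\chi_N(y)=\chi_N(x)=1$, and \eqref{key} follows.

We pass to the profiles, whose partial derivatives are measures carried by faces of cubes. Let $\zeta\in C_c^\infty$ and $1\le j\le d$. By \eqref{key} and \eqref{small}, $\int|\zeta|\,d|\partial_jw_N|\le\int|\zeta|\,d|\partial_j\psi_N|+o(1)$. We sum over the faces $\Phi$, orthogonal to the $j$-th direction and meeting the support of $\zeta$, that separate two cubes of side $\tau$. The Cauchy--Schwarz inequality gives
\[
\int|\zeta|\,d|\partial_j\psi_N|=\sum_\Phi|\sigma_B-\sigma_{B'}|\int_\Phi|\zeta|\le\Big(\tau^{d-2}\sum_\Phi(\sigma_B-\sigma_{B'})^2\Big)^{\frac12}\Big(\tau\sum_\Phi\int_\Phi\zeta^2\Big)^{\frac12}.
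\]
With \eqref{en} we conclude that
\begin{equation}\label{bv}
\limsup_N\int|\zeta|\,d|\partial_jw_N|\le\sqrt{c_1a}\;\|\zeta\|_2.
\end{equation}
In particular $w_N$ is bounded in $BV_{\rm loc}$. Along a further subsequence, the same for all $\ve$, it converges in $L^1_{\rm loc}$ and a.e.\ to a function $w^\ve$. By \eqref{bv}, $|\int w^\ve\partial_j\zeta|\le\sqrt{c_1a}\,\|\zeta\|_2$ for all $\zeta$, that is,
\begin{equation}\label{grad}
\|\partial_jw^\ve\|_2\le\sqrt{c_1a},\quad\text{for all $\ve$ and } j.
\end{equation}

\emph{Step 4: identification of $\rho$.} Let $p_N$ and $s_N$ be the profiles of the functions equal to $p_B$ and to $|\cS_N\cap B|/|B|$ on each $L_0$-box $B$. Then $s_N\le p_N$, and $s_N\to\rho$ in $\cM$. By \eqref{reg} iv), \eqref{chain} and \eqref{small}, used for all $\ve$, $F(p_N)\to\psi\wedge b_*$ locally in measure. By \eqref{F}, $p_N\vee\theta(u_*)\to\theta((\psi\wedge b_*)^2)$ locally in measure. Consequently
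\begin{equation}\label{dom}
\rho\le\theta\big((\psi\wedge b_*)^2\big)\text{ a.e.,}\quad\text{and}\quad p_N\to\theta(\psi^2)\text{ locally in measure on }\{\psi<b_*\}.
\end{equation}
Outside $Y$, $p_N$ vanishes where $\psi_N\ge b_*+2\ve$, by \eqref{chain} and the definition of a bad box. So $\rho=0$ a.e.\ on $\{\psi>b_*\}$.

Outside $Y$, where $\psi_N\le b_*-2\ve$, the $L_0$-boxes are well connected, and $s_N=p_N\chi_N$ by \eqref{prop}. On $\{\psi<b_*-2\ve\}$ we have $\chi_N=w_N/(b_*-2\ve-\psi_N)\to1\{w^\ve>0\}$ a.e. Hence, a.e.\ on this set,
\begin{equation}\label{ident}
\rho=\theta(\psi^2)\,1\{w^\ve>0\}\quad\text{and}\quad w^\ve=(b_*-2\ve-\psi)\,1\{w^\ve>0\}.
\end{equation}
As $\ve$ is arbitrary, the first part of ii) holds with $\cU=\{\psi<b_*,\,\rho>0\}$. The second part holds because a well connected box meets a large cluster.

By ii) and \eqref{F}, $F(\rho)=\psi1_\cU+b_*1_{\cU^c}$. Since $w^\ve=0$ on $\{\psi\ge b_*-2\ve\}$, \eqref{ident} shows that $w^\ve=(b_*-2\ve-F(\rho))_+$. Letting $\ve\to0$ in \eqref{grad}, we find that $\nabla F(\rho)\in L^2(\IR^d)$. Finally $F(\rho)$ agrees with $\psi$ on $\cU$ and with a constant on $\cU^c$. So $\nabla F(\rho)=1_\cU\nabla\psi$, and iii) is proved.
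\end{proof}

On $\{\psi<b_*\}$ one has $1_\cU=(b_*-F(\rho))/(b_*-\psi)$. A Sobolev function with values in $\{0,1\}$ is locally constant. Therefore,
\begin{equation}\label{01}
\text{if $\psi$ is smooth, $1_\cU$ is a.e.\ constant on each connected open subset of $\{\psi<b_*\}$.}
\end{equation}

Proposition \ref{prop:lim} only sees distances of order $N$. The next lemma is what will distinguish the infinite cluster from the finite ones.

\begin{lemma}\label{lem:tight}
For large $N$, on $\Omega_N(a)$, the union of the large finite clusters that meet $B(0,N^2)$ is contained in a finite set $Z$ with
\begin{equation}\label{tight}
\per(Z)\le c(u,a)N^{d-1}\quad\text{and}\quad|Z|\le c(u,a)N^d.
\end{equation}
\end{lemma}

\begin{proof}
Fix one $\ve$. Let $Y'$ be the union of the following boxes in $\Lambda$: the $\ve$-bad boxes, the $\ve$-rough boxes of all sizes, and the $L_2$-boxes in \eqref{reg} ii). By \eqref{reg} and \eqref{count}, $\per(Y')\le c(u,a)N^{d-1}$. Let $Z$ be the union of $Y'$ and of the $L_0$-boxes that meet the clusters in question. These boxes lie in $\Lambda'$ by \eqref{reg} vi).

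An $L_0$-box $B\subseteq Z\setminus Y'$ meets $W$, is not bad, and satisfies $|\sigma_B-\sqrt u|\le2\ve$ by \eqref{chain}. Recall that $3\ve<|b_*-\sqrt u|$. If $u>u_*$, there is no such box. If $u<u_*$, it is well connected, and its neighbors are in $Z$ by \eqref{prop}. In both cases every edge leaving $Z$ leaves $Y'$, so $\per(Z)\le\per(Y')$. The bound on $|Z|$ follows from the isoperimetric inequality.
\end{proof}

We end this section with the change of measure used for the lower bounds.

\begin{lemma}\label{lem:tilt}
Let $\psi$ be smooth, positive, and equal to $\sqrt u$ outside a compact set. Let $\wt\IP_N=\IP_f$, with $f=\psi(\cdot/N)/\sqrt u$. If $\wt\IP_N[E_N]$ is bounded away from $0$ along a sequence, then along this sequence
\begin{equation}\label{ent}
\liminf_NN^{2-d}\log\IP[E_N]\ge-\cD(\psi).
\end{equation}
Moreover, there are events $\wt\Omega_N$ with $\wt\IP_N[\wt\Omega_N]\to1$ such that every sequence $\omega_N\in\wt\Omega_N$ is $(\cD(\psi)+1)$-regular and satisfies $\ell_N\,dz\to\psi^2dz$ (with $x_N=0$).
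\end{lemma}

\begin{proof}
Lemma \ref{lem:conc}, applied to the blow-ups of cubes, shows that $\ell_N\,dz\to\psi^2dz$ vaguely in $\wt\IP_N$-probability. Hence $N^{2-d}\langle V_f,L^u\rangle\to-\frac1{2d}\int\psi\,\Delta\psi=\cD(\psi)$ in $\wt\IP_N$-probability. Since $\IP=e^{-\langle V_f,L^u\rangle}\wt\IP_N$, \eqref{ent} follows. By \eqref{ent} and \eqref{omega}, $\wt\IP_N[\Omega_N(\cD(\psi)+1)]\to1$. This gives the last claim.
\end{proof}

\section{The large deviation principle and the excess event}

In this section we prove the main theorem and apply it to $\cA_N^\infty$. We assume that $0<u<u_*$, and write $\ell_N(z)=L^u_{[Nz]}$ and $\rho_N(z)=1\{[Nz]\in\cC^u_\infty\}$.

\begin{theorem}\label{thm:ldp}
The function $I_u$ in \eqref{0.6} has compact level sets in $\cM$. For closed $C\subseteq\cM$ and open $G\subseteq\cM$,
\begin{equation}\label{ldp}
\limsup_N\frac1{N^{d-2}}\log\IP[\rho_N\in C]\le-\inf_CI_u,\qquad\liminf_N\frac1{N^{d-2}}\log\IP[\rho_N\in G]\ge-\inf_GI_u.
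\end{equation}
\end{theorem}

\begin{proof}
\emph{Level sets.} Let $\rho^n\to\rho$ in $\cM$, with $I_u(\rho^n)\le a$. Along a subsequence $F(\rho^n)\to\psi$ a.e., with $\psi-\sqrt u\in D^1(\IR^d)$ and $\cD(\psi)\le a$. By \eqref{F}, $\rho^n\vee\theta(u_*)\to\theta(\psi^2)$ a.e. So $\rho=\theta(\psi^2)$ on $\{\psi<b_*\}$, and $\rho\le\theta(u_*)$ on $\{\psi=b_*\}$. Thus $F(\rho)=\psi$ and $I_u(\rho)\le a$. The level sets are closed, hence compact.

\emph{Upper bound.} Let $(\psi,\rho)$ be a limit of an $a$-regular sequence, with $x_N=0$ and $\cS_N=\cC^u_\infty$. We show that
\begin{equation}\label{fin}
F(\rho)-\sqrt u\in D^1(\IR^d),\quad\text{and hence}\quad I_u(\rho)=\frac1{2d}\int_\cU|\nabla\psi|^2dz\le a.
\end{equation}
Along a further subsequence the profile of the union of all large clusters converges to some $\rho'\ge\rho$. By Lemma \ref{lem:tight}, $\int(\rho'-\rho)\,dz<\infty$. By Proposition \ref{prop:lim} ii), $\rho'-\rho=\theta(\psi^2)$ on $\{\psi<b_*\}\setminus\cU$. Pick $b\in(\sqrt u,b_*)$. Then $\{\psi\le b\}\setminus\cU$ has finite measure, and so does $\{\psi>b\}$. Thus $F(\rho)=\psi$ outside a set of finite measure, and \eqref{fin} follows from Proposition \ref{prop:lim} i) and iii).

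Now let $0<a<\inf_CI_u$. If $\{\rho_N\in C\}$ met $\Omega_N(a)$ for infinitely many $N$, \eqref{fin} would provide $\rho\in C$ with $I_u(\rho)\le a$. So these events are eventually disjoint, and \eqref{omega} yields the upper bound.

\emph{Lower bound.} Call $\psi$ \emph{simple} if it is as in Lemma \ref{lem:tilt}, $\{\psi<b_*\}$ is connected, and $\{\psi=b_*\}$ is negligible. For simple $\psi$, consider a limit $\rho$ of $\rho_N$ along a sequence $\omega_N\in\wt\Omega_N$. We just saw that $\cU^c$ has finite measure. By \eqref{01}, $\cU=\{\psi<b_*\}$ a.e., and thus $\rho=\theta(\psi^2)$. It follows that $\rho_N\to\theta(\psi^2)$ in $\wt\IP_N$-probability. By \eqref{ent}, the $\liminf$ in \eqref{ldp} is at least $-\cD(\psi)$ whenever $\theta(\psi^2)\in G$.

It remains to show that if $\rho\in G$ and $I_u(\rho)<a$, there is a simple $\psi$ with $\theta(\psi^2)\in G$ and $\cD(\psi)<a$. With $\psi=F(\rho)$ we can write
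\begin{equation}\label{q}
\rho=\theta(\psi^2)(1-q),\quad\text{where $0\le q\le1$ and $q=0$ outside }\{\psi=b_*\}.
\end{equation}
(If $\theta(u_*)=0$ one can take $q=0$.) We modify $(\psi,q)$ twice, keeping $\theta(\psi^2)(1-q)$ in $G$ and $\cD(\psi)<a$.

First, take $\varphi_n\in C_c^\infty$ converging to $\psi-\sqrt u$ in $D^1(\IR^d)$ and a.e. Take smooth maps $T_j:\IR\to(0,b_*]$ that fix $\sqrt u$, equal $b_*$ on $[b_*-\frac1j,\infty)$, converge to the identity on $[0,b_*]$, and have Lipschitz constants tending to $1$. Replace $\psi$ by $T_j(\sqrt u+\varphi_n)$ and $q$ by $q\,1\{\sqrt u+\varphi_n>b_*-\frac1j\}$. As $n\to\infty$ and then $j\to\infty$, the function in \eqref{q} converges a.e.\ to $\rho$. So we can assume that $\psi\le b_*$ is as in Lemma \ref{lem:tilt}, and that $q$ vanishes outside a bounded open set $O\subseteq\{\psi=b_*\}$.

Second, $q$ is a weak-$*$ limit of indicator functions of finite unions of disjoint closed Euclidean balls in $O$. Indeed, cut $O$ into small cubes, and fill the right proportion of each with the help of Vitali's covering theorem. So we can assume that $q=1_H$, where $H$ is such a union, with centers $z_i$ and radii $r_i$.

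Now let $\xi\ge0$ in $C_c^\infty$ be positive on $\{\psi=b_*\}$, and set $\psi_t=\psi-t\,\xi\prod_i(|z-z_i|^2-r_i^2)$. For small $t>0$, $\psi_t$ is positive, $\{\psi_t<b_*\}=H^c$ and $\{\psi_t=b_*\}=\partial H$. So $\psi_t$ is simple. As $t\downarrow0$, $\theta(\psi_t^2)\to\theta(\psi^2)1_{H^c}$ a.e., and $\cD(\psi_t)\to\cD(\psi)$. This completes the proof.
\end{proof}

Before turning to $\cA_N^\infty$ we record some properties of the problem \eqref{0.3}, whose minimum is attained by Theorem 2 of \cite{SzC1}. Let $\varphi\ge0$ belong to $D^1(\IR^d)$. For $\lambda\ge1$ one has $m(\varphi(\lambda\,\cdot))\ge\lambda^{-d}m(\varphi)$ and $\cD(\varphi(\lambda\,\cdot))=\lambda^{2-d}\cD(\varphi)$. Hence
\begin{equation}\label{dil}
\cD(\varphi)\ge\big(m(\varphi)/\nu\big)^{\frac{d-2}d}\,\ov J_{u,\nu},\quad\text{when } m(\varphi)\ge\nu.
\end{equation}
Fix $\zeta_0\ge0$ in $C_c^\infty$, equal to $1$ on $D$. By \eqref{strict}, with $c_2=2\sqrt u/g(0,0)$,
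\begin{equation}\label{add}
1-m(\varphi+t\zeta_0)\le e^{-c_2t}\,(1-m(\varphi)),\quad\text{for } t\ge0.
\end{equation}
Truncation at $b_*-\sqrt u$, and harmonic replacement in a ball outside $D$, do not change $m(\varphi)$. Together with the maximum principle and \eqref{dil}, this shows that any minimizer satisfies
\begin{equation}\label{mini}
\varphi\le b_*-\sqrt u,\quad\text{$\varphi$ is harmonic and smaller than $b_*-\sqrt u$ outside $D$},\quad m(\varphi)=\nu.
\end{equation}
(If $\ov J_{u,\nu}=0$, then $\varphi=0$ and $\nu=\theta_0(u)$.) Below, distances refer to fixed metrics for the vague topology and for $\cM$.

\begin{theorem}\label{thm:excess}
For $0<u<u_*$ and $\theta_0(u)\le\nu<1$,
\begin{equation}\label{exc}
\lim_N\frac1{N^{d-2}}\log\IP\big[|D_N\setminus\cC^u_\infty|\ge\nu|D_N|\big]=-\ov J_{u,\nu}.
\end{equation}
Moreover, under $\IP[\,\cdot\,|\cA^\infty_N]$ the distance from $(\ell_N,\rho_N)$ to the set of pairs
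\begin{equation}\label{pairs}
\big((\sqrt u+\varphi)^2,\ 1-\ov\theta_0((\sqrt u+\varphi)^2)\big),\quad\text{with $\varphi$ a minimizer of \eqref{0.3}},
\end{equation}
tends to $0$ in probability.
\end{theorem}

\begin{proof}
Let $(\psi,\rho)$ be a limit of an $a$-regular sequence $\omega_N\in\cA^\infty_N$. By \eqref{fin}, $\varphi=(F(\rho)-\sqrt u)_+$ belongs to $D^1(\IR^d)$. We have
\begin{equation}\label{adm}
\frac1{|D|}\int_D(1-\rho)\,dz\ge\nu\quad\text{and}\quad1-\rho\le\ov\theta_0(F(\rho)^2)\le\ov\theta_0\big((\sqrt u+\varphi)^2\big).
\end{equation}
So $m(\varphi)\ge\nu$. At a.e.\ point $\nabla\varphi$ equals $\nabla\psi$ or $0$, whence
\begin{equation}\label{split}
\ov J_{u,\nu}\le\cD(\varphi)\le\cD(\varphi)+\cD(\psi-\varphi)=\cD(\psi)\le a.
\end{equation}
Thus $\cA^\infty_N$ and $\Omega_N(a)$ are eventually disjoint when $a<\ov J_{u,\nu}$. This gives the upper bound in \eqref{exc}.

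For the lower bound, let $\varphi$ be a minimizer, $t>0$, and $\rho=1-\ov\theta_0((\sqrt u+\varphi+t\zeta_0)^2)$. Then $F(\rho)=(\sqrt u+\varphi+t\zeta_0)\wedge b_*$, so $I_u(\rho)\le\cD(\varphi+t\zeta_0)$. By \eqref{add} the average of $1-\rho$ over $D$ exceeds $\nu$. Hence $\rho$ has an open neighborhood $G$ with $\{\rho_N\in G\}\subseteq\cA^\infty_N$ for large $N$. We apply Theorem \ref{thm:ldp} and let $t\to0$.

For the last claim it suffices, by \eqref{cond}, to identify the limits $(\psi,\rho)$ of sequences in $\cA^\infty_N$ that are $a$-regular for all $a>\ov J_{u,\nu}$. By \eqref{split}, $\varphi=(F(\rho)-\sqrt u)_+$ is then a minimizer, and $\psi=\sqrt u+\varphi$. In particular $F(\rho)\ge\sqrt u$, so $F(\rho)=\psi$. The inequality $1-\rho\le\ov\theta_0(\psi^2)$ in \eqref{adm} is an equality where $\psi<b_*$, and hence outside $D$ by \eqref{mini}. It is also an equality a.e.\ in $D$, because $m(\varphi)=\nu$. So $(\psi^2,\rho)$ is of the form \eqref{pairs}.
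\end{proof}

\section{On the presence of droplets}

In this section we characterize the existence of droplets in terms of the function $\theta$. The arguments are analytic. Condition \eqref{0.8} is the analogue of V\'azquez's condition \cite{Vaz} for the failure of the strong maximum principle in semilinear equations. We have no convexity information on $\theta$, so we work with competitors rather than with an Euler--Lagrange equation.

\begin{theorem}\label{thm:drop}
Let $0<u<u_*$.
\begin{itemize}
\item[\rm i)] If \eqref{0.8} holds, then for any compact subset $D'$ of the interior of $D$ and all $\nu$ close enough to $1$, every minimizer of \eqref{0.3} equals $b_*-\sqrt u$ a.e.\ on $D'$.
\item[\rm ii)] If \eqref{0.8} fails, then for all $\nu\in[\theta_0(u),1)$, every minimizer is a.e.\ smaller than $b_*-\sqrt u$.
\end{itemize}
\end{theorem}

By Theorem \ref{thm:excess}, the limiting densities of the infinite cluster under $\IP[\,\cdot\,|\cA^\infty_N]$ vanish on $D'$ in the first case, and are a.e.\ positive in the second case.

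\begin{proof}
Set $\Theta(t)=1-\ov\theta_0((b_*-t)^2)$ for $0\le t\le b_*$. This function is non-decreasing, vanishes only at $0$, and \eqref{0.8} means that $\Theta^{-1/2}$ is integrable near $0$. Let $\varphi$ be a minimizer and $w=b_*-\sqrt u-\varphi$. By \eqref{mini}, $w\ge0$ and $\int_D\Theta(w)=|D|(1-\nu)$.

Consider $w'$ with values in $[0,b_*-\sqrt u]$ such that $w'-w\in H^1(\IR^d)$. Set $\varphi'=b_*-\sqrt u-w'$ and $\delta=|m(\varphi')-\nu|$. If $w'\le w$, then $m(\varphi')/\nu\ge1+\delta$, and \eqref{dil} gives
\begin{equation}\label{down}
\cD(w')-\cD(w)\ge c\,\ov J_{u,\nu}\int_D\big(\Theta(w)-\Theta(w')\big)dz.
\end{equation}
If $w'\ge w$, then by \eqref{add}, $m(\varphi'+t\zeta_0)\ge\nu$ for $t=\delta/(c_2(1-\nu))$. So $\cD(w)^{1/2}\le\cD(w')^{1/2}+ct$, and
\begin{equation}\label{up}
\cD(w)-\cD(w')\le c(u,\nu)\int_D\big(\Theta(w')-\Theta(w)\big)dz.
\end{equation}

i) We assume that $\nu\ge(1+\theta_0(u))/2$, so that $\ov J_{u,\nu}\ge c(u)$. We use \eqref{down} with $w'=(w-s\xi)_+$, where $\xi\ge0$ is a test function and $s\downarrow0$. This shows that $w$ is subharmonic, and we take its upper semi-continuous version.

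Suppose that $w\le t$ on a ball $\IB(z,r)\subseteq D$. Let $w'=w\wedge t(2|\cdot-z|/r-1)_+$ in this ball, and $w'=w$ elsewhere. Then \eqref{down} gives $\int_{\IB(z,r/2)}\Theta(w)\le c(u)\,t^2r^{d-2}$. Take $r=r(t)=c_3\,t\,\Theta(t/4)^{-1/2}$, with $c_3=c_3(u)$ large. Then $\{w>t/4\}$ fills at most a quarter of $\IB(z,r/2)$. By the sub-mean inequality,
\begin{equation}\label{half}
w\le t\text{ on }\IB(z,r(t))\subseteq D\quad\text{implies}\quad w(z)\le t/2.
\end{equation}
Now $\sum_{k\ge0}r(2^{-k}t)\le8c_3\int_0^t\Theta^{-1/2}$. We fix $t$ so small that this is less than $d_0$, half the distance from $D'$ to $\partial D$. As $\nu\to1$, $\int_Dw\to0$ uniformly over the minimizers. By the sub-mean inequality, for $\nu$ close to $1$, $w\le t$ on the $d_0$-neighborhood of $D'$. Iterating \eqref{half}, we find that $w\le2^{-k}t$ on $D'$ for all $k$.

ii) Let $0<t\le b_*-\sqrt u$ and $v=w\wedge t$. Let $h$ be harmonic in $\IB(z,s)$, with the same boundary values as $v$. Then $h\le t$, and $(h-w)_+=(h-v)_+$ belongs to $H^1_0(\IB(z,s))$. Take $w'=w\vee h$ in the ball, and $w'=w$ elsewhere. Since $h$ is harmonic, \eqref{up} reads
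\[
\cD\big((h-v)_+\big)=\cD(w)-\cD(w')\le c(u,\nu)\,\Theta(t)\,s^d.
\]
By the Poincar\'e inequality, the average of $h-v$ over the ball is at most $c(u,\nu)\,s\,\Theta(t)^{1/2}$. Let $\alpha(s)$ be the average of $v$ over $\IB(z,s)$. The average of $h$ over the ball is that of $v$ over the sphere, which equals $\alpha(s)+s\,\alpha'(s)/d$ for a.e.\ $s$. So $\alpha'(s)\le c_4\Theta(t)^{1/2}$, with $c_4=c_4(u,\nu)$. Integrating, for a.e.\ $z$ and all $s>0$,
\begin{equation}\label{super}
w(z)\ge\alpha(s)-c_4\,s\,\Theta(t)^{1/2}.
\end{equation}
By \eqref{mini}, $w\ge t_0>0$ on some ball $\IB(z_0,1)$. Set $\beta=4^{-d}/2$ and $s(t)=1\wedge(\beta t\,\Theta(t)^{-1/2}/c_4)$. Suppose that $w\ge t$ a.e.\ on $\IB(z_0,r)$, with $r\ge1$. For $z\in\IB(z_0,r+s(t)/2)$, the set $\IB(z,s(t))\cap\IB(z_0,r)$ contains a ball of radius $s(t)/4$, so $\alpha(s(t))\ge2\beta t$. By \eqref{super}, $w\ge\beta t$ a.e.\ on $\IB(z_0,r+s(t)/2)$. As $\Theta^{-1/2}$ is monotone and not integrable near $0$, $\sum_ks(\beta^kt_0)=\infty$. By iteration, $w$ is essentially bounded away from $0$ on every ball.
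\end{proof}

\section{The volume of a finite cluster}

In this section we prove \eqref{0.9} and describe the shape of a large finite cluster. The level $u$ is again any positive number different from $u_*$. The constraint in \eqref{0.10} forces $|\IB_r|\ge1$, so that $0<\kappa_u<\infty$. We denote by $\cW\subseteq\cM$ the set of functions $\theta((b_*-w)^2)\,1_{\IB_r}$, where $(r,w)$ attains the infimum in \eqref{0.10}.

\begin{theorem}\label{thm:fin}
For $u>0$, $u\ne u_*$,
\begin{equation}\label{tail}
\lim_n\frac1{n^{(d-2)/d}}\log\IP[n\le|\cC^u(0)|<\infty]=-\kappa_u.
\end{equation}
The set $\cW$ is non-empty, and conditionally on $E_N=\{N^d\le|\cC^u(0)|<\infty\}$, in probability,
\begin{equation}\label{shape}
N^{-d}\,|\cC^u(0)|\to1\quad\text{and}\quad\inf_{x\in\IZ^d}{\rm dist}\big(1_{\cC^u(0)}(x+[N\,\cdot\,]),\cW\big)\to0.
\end{equation}
\end{theorem}

We begin with a rearrangement inequality.

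\begin{lemma}\label{lem:rearr}
Let $(\psi,\rho)$ be a limit as in Proposition \ref{prop:lim}, with $\mu=\int\rho\,dz<\infty$. Then $\cD(\psi)\ge\kappa_u\,\mu^{(d-2)/d}$. If $\mu=1$ and $\cD(\psi)=\kappa_u$, then a translate of $\rho$ belongs to $\cW$.
\end{lemma}

\begin{proof}
We can assume that $\mu>0$. Let $A=\{\rho>0\}$, so that $\cU\subseteq A\subseteq\cU\cup\{\psi=b_*\}$ up to negligible sets. Where $\psi$ is close to $\sqrt u$, $\rho$ is either $0$ or bounded below by a positive constant. So $A$ has finite measure, and we define $r$ by $|\IB_r|=|A|$. Set
\[
w=b_*-F(\rho)=(b_*-\psi)1_\cU,\qquad h=(\psi+w-\sqrt u)/(b_*-\sqrt u).
\]
Then $w\in H^1(\IR^d)$ vanishes outside $A$, $h\in D^1(\IR^d)$ equals $1$ on $A$, and $\rho\le\theta((b_*-w)^2)1_A$. By Proposition \ref{prop:lim} iii),
\begin{equation}\label{two}
\cD(\psi)=(b_*-\sqrt u)^2\,\cD(h)+\cD(w).
\end{equation}
Let $h^*$ and $w^*$ be the symmetric decreasing rearrangements of $|h|$ and $w$. Recall that $h_r$ is the unique minimizer of $\cD$ among the functions of $D^1(\IR^d)$ that are at least $1$ on $\IB_r$. By the P\'olya--Szeg\H{o} inequality, $\cD(h)\ge\cD(h^*)\ge\cD(h_r)$ and $\cD(w)\ge\cD(w^*)$. Also $w^*\in H^1_0(\IB_r)$, and $\int_{\IB_r}\theta((b_*-w^*)^2)=\mu'$, where $\mu'=\int_A\theta((b_*-w)^2)\ge\mu$. After a dilation, \eqref{two} and \eqref{0.10} give $\cD(\psi)\ge\kappa_u(\mu')^{(d-2)/d}$.

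If $\mu=1$ and $\cD(\psi)=\kappa_u$, then $\mu'=1$, so $\rho=\theta((b_*-w)^2)1_A$. Moreover $\cD(h)=\cD(h^*)$ and $h^*=h_r$. The theorem of Brothers and Ziemer \cite{BZ} states that when equality holds in the P\'olya--Szeg\H{o} inequality and $\{\nabla h^*=0,\ 0<h^*<\sup h^*\}$ is negligible, $|h|$ is a translate of $h^*$. Since $A\subseteq\{|h|\ge1\}$ and $|A|=|\IB_r|$, the set $A$ is a translate of $\IB_r$. By \eqref{two}, after this translation $(r,w)$ attains the infimum in \eqref{0.10}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
By monotonicity it is enough to prove \eqref{tail} for $n=N^d$.

\emph{Upper bound.} Consider an $a$-regular sequence $\omega_N\in E_N$. Then $\cC^u(0)$ is contained in the set $Z$ of Lemma \ref{lem:tight}, and along a subsequence $N^{-d}|\cC^u(0)|\to\mu\in[1,\infty)$. Let $0<\eta<\frac12$. For an $L_2$-box $B$ with $|Z\cap B|\le\eta|B|$, the relative isoperimetric inequality in $B$ bounds $|Z\cap B|$ by $c\,\eta^{1/d}N$ times the number of edges of $B$ that leave $Z$. By \eqref{tight} these boxes contain in total at most $c(u,a)\eta^{1/d}N^d$ points of $Z$, and there are at most $c(u,a)/\eta$ other $L_2$-boxes.

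Among the latter we keep those that meet $\cC^u(0)$. They lie in $\Lambda'$. Along a subsequence they split into $k$ groups of diameter $O(N)$, whose mutual distances are much larger than $N$. We apply Proposition \ref{prop:lim} with $\cS_N=\cC^u(0)$ and one center in each group. We obtain limits $(\psi_i,\rho_i)$, with masses $\mu_i=\int\rho_i\,dz\le\mu$. By the above and Lemma \ref{lem:rearr},
\begin{equation}\label{masses}
\textstyle\sum_i\mu_i\ge\mu-c(u,a)\,\eta^{1/d}\quad\text{and}\quad\kappa_u\sum_i\mu_i^{(d-2)/d}\le\sum_i\cD(\psi_i)\le a.
\end{equation}
The function $t\mapsto t^{(d-2)/d}$ is subadditive, and $\eta$ is arbitrary, so $a\ge\kappa_u$. With \eqref{omega} this proves the upper bound.

\emph{Lower bound.} Let $a>\kappa_u$. We take a nearly optimal pair in \eqref{0.10}, dilate it slightly, and approximate. This provides $r>0$, $w\in C_c^\infty(\IB_r)$ with $0\le w<b_*$, and $h\in C_c^\infty$ with $0\le h\le1$, equal to $1$ on a neighborhood of the closure of $\IB_r$, such that
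\[
\int_{\IB_r}\theta\big((b_*-w)^2\big)dz>1\quad\text{and}\quad(b_*-\sqrt u)^2\,\cD(h)+\cD(w)<a.
\]
Choose $r'>r$ and $\zeta\in C_c^\infty$ with $\zeta=-1$ on $\IB_r$, and $\zeta=h=1$ near the sphere $\{|z|=r'\}$. For small $t>0$ the function $\psi=\sqrt u+(b_*-\sqrt u)h-w+t\zeta$ is positive, and $\cD(\psi)<a$. It equals $b_*+t$ near this sphere, it is smaller than $b_*$ on $\IB_r$, and $\mu_0=\int_{\IB_r}\theta(\psi^2)\,dz>1$. We use the measures $\wt\IP_N$ of Lemma \ref{lem:tilt}.

We first show that for large $N$, on $\wt\Omega_N$, some cluster has at least $N^d$ points in $N\IB_r$. Suppose that this fails along a sequence. By Proposition \ref{prop:lim} ii) and \eqref{01}, for any unions $\cS_N$ of large clusters, the limit points of $N^{-d}|\cS_N\cap N\IB_r|$ belong to $\{0,\mu_0\}$. For the union of all large clusters the limit is $\mu_0$. For the large cluster with the most points in $N\IB_r$ the limit must be $0$, because $\mu_0>1$. Adding the large clusters one at a time, we can then build sets $\cS_N$ for which the limit is $\mu_0/2$, a contradiction.

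Next, fix $\ve<t$, and let $B$ be an $L_0$-box that meets $\{x;\,||x|-Nr'|\le1\}$. For large $N$, $V_f$ vanishes on the corresponding set $U$. So the density of $\wt\IP_N$ is measurable for the $\sigma$-algebra $\cF$ of Lemma \ref{lem:dec} (with $k=1$), and $\wt\IP_N[B\text{ is $\ve$-bad}]\le e^{-L_0^c}$. By Lemma \ref{lem:conc}, $\wt\IP_N[\sigma_B<b_*+\ve]\le e^{-L_0^c}$ as well. With $\wt\IP_N$-probability tending to $1$, none of these boxes meets $W$, and then all clusters that meet $N\IB_r$ are finite.

By \eqref{ent}, for large $N$, with $\IP$-probability at least $e^{-aN^{d-2}}$ some point of $N\IB_r$ belongs to a finite cluster with at least $N^d$ points. Translation invariance gives $\IP[E_N]\ge c(r)N^{-d}e^{-aN^{d-2}}$. This completes the proof of \eqref{tail}.

\emph{The shape.} By \eqref{cond} it suffices to show that any sequence $\omega_N\in E_N$ that is $a$-regular for all $a>\kappa_u$ has a subsequence along which \eqref{shape} holds. We use the first inequality of \eqref{masses} with $a=\kappa_u+1$, and the second with $a\downarrow\kappa_u$. We get $\sum_i\mu_i^{(d-2)/d}\le1$, and hence
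\[
\mu-c(u)\,\eta^{1/d}\le\textstyle\sum_i\mu_i\le(\max_i\mu_i)^{2/d}\le1.
\]
So $\mu=1$, and $\max_i\mu_i\to1$ as $\eta\to0$. Fix a subsequence and centers $x_N$ whose limit $(\psi,\rho)$ has mass larger than $\frac12$. We repeat the construction along this subsequence with smaller $\eta$. The total mass is $1$, so any centers with limiting mass larger than $\frac12$ stay within distance $O(N)$ of $x_N$, and their limit has the same mass as $\rho$. Thus $\int\rho\,dz=1$. As $\cD(\psi)\le\kappa_u$, Lemma \ref{lem:rearr} shows that a translate of $\rho$ lies in $\cW$. This proves \eqref{shape}, and that $\cW$ is non-empty.
\end{proof}

\begin{remark}\label{rem:open}
1) Theorem \ref{thm:drop} reduces the existence of droplets to \eqref{0.8}, which we leave open. This condition holds if $\theta(v)\ge c(u_*-v)^\beta$ on $[0,u_*)$ for some $\beta<2$. In particular it would follow from the mean-field bound $\beta=1$, which is classical for Bernoulli percolation but, to our knowledge, not available for the vacant set.

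\smallskip\noindent
2) We do not know whether the minimizers in \eqref{0.3} and \eqref{0.10} are unique. If they are, Theorems \ref{thm:excess} and \ref{thm:fin} give the convergence of the conditioned profiles to a deterministic limit (up to translations in the second case).

\smallskip\noindent
3) Proposition \ref{prop:lim} uses the model only through \eqref{reg} and the properties of $\theta$. It is natural to expect that the same approach applies to the level sets of the Gaussian free field, for which the analogue of the asymptotics of $\IP[\cA_N]$ is conjectured in the introduction of \cite{SzBubble}. We have not carried this out.
\end{remark}

\end{document}
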